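\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\hr}{\hat\rho}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Supersonic Flow past an Arbitrary Cone]
{Vanishing Viscosity Method for Supersonic Flow past an Arbitrary Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Three-dimensional steady potential flow of a polytropic gas with $\gamma\in(1,2)$ is constructed past a cone of arbitrary cross-section. The cone is only required to lie in a circular cone of half-angle $\beta<\pi/2$ about the direction of the stream. For every Mach number above a threshold depending only on $\gamma$ and $\beta$, there is a global conical entropy solution attached at the vertex and satisfying the slip condition. The artificial viscosity has an invariant region which excludes local minima of the potential, and the Gauss--Bonnet formula then bounds the entropy dissipation. Strong convergence is obtained from Loewner--Morawetz entropy pairs, with no assumption on stagnation, cavitation, or the flow angle.
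\end{abstract}
\maketitle

\section{Introduction}

The supersonic flow past a circular cone at zero incidence was determined by Busemann \cite{Bu} and Taylor--Maccoll \cite{TM}. When the Mach number exceeds a value depending on the opening of the cone, a conical shock is attached at the vertex, and the flow behind it solves an ordinary differential equation (see \cite{CF}). For other cones the flow is still expected to be constant along rays, but it is governed by a nonlinear equation of mixed type on the sphere. It may contain embedded shocks and vacuum regions, in a pattern not known in advance. The existence theory for polytropic gases has therefore been perturbative. It covers bodies close to a circular cone \cite{Ch,CXY,LWY,LL} and thin delta wings with the shock attached to the leading edges \cite{CY}. Nonperturbative results for wings are available for the Chaplygin gas, whose shocks are characteristic \cite{HLY,LY}. To our knowledge, existence for a polytropic gas and a general cone has been open.

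The aim of this paper is to prove such an existence theorem for potential flow. Let $1<\gamma<2$ and $0<\beta<\beta'<\pi/2$. We show in Theorem \ref{main} that there is $M_0(\gamma,\beta,\beta')$ with the following property. For every Mach number $M_\infty\ge M_0$ and every closed cone within the angle $\beta$ of the direction of the stream, there is a conical entropy solution which satisfies the slip condition and equals the free stream beyond the angle $\beta'$. No symmetry, convexity, or regularity of the cone is required. Circular cones at large incidence and delta wings with subsonic or supersonic leading edges are included.

The strategy comes from the work of Chen--Slemrod--Wang \cite{CSW} on Morawetz's program \cite{M85,M95} for plane transonic flow. One designs a viscosity with an invariant region, estimates the dissipation by the entropy of Osher--Hafez--Whitlow \cite{OHW}, and applies compensated compactness to entropy pairs generated by a Tricomi-type equation. The convergence theorem of \cite{CSW} assumes that there is no stagnation, and the theorem of Chen--Giron--Schulz \cite{CGS}, which allows cavitation, concerns supersonic flow with $\gamma=3$. Neither applies here, since the cross-flow on the sphere changes type and must be expected to stagnate. We replace the missing bounds by topological information on the level curves of the potential.

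Several other ideas are borrowed. A viscous correction of Bernoulli's law which keeps the potential was used by Gamba--Morawetz \cite{GM}. Exponential entropies were used for compactness by DiPerna \cite{Di} and Morawetz \cite{M85}, and algebraic identities among several commutation relations by Lions--Perthame--Souganidis \cite{LPS}. The cuts in Section 7 resemble the minimal connections of Brezis--Coron--Lieb \cite{BCL}.

Some questions are left open. Our $M_0$ is obtained by contradiction, so we do not locate the Mach number at which the shock detaches. We do not prove uniqueness or piecewise smoothness. The restriction $\gamma<2$ makes the density a Lipschitz function of the speed; it admits air and the monatomic gases.

Nine sections follow. In Section 2 we reduce the conical equation to a plane one with a source. In Section 3 we introduce the viscous problem, and in Section 4 we estimate its dissipation. In Section 5 we show that the free stream enters without loss of mass when $M_\infty$ is large. Entropy pairs are constructed in Section 6, their $H^{-1}$ compactness is proved in Section 7, and the Young measure is reduced in Section 8. Section 9 contains the main theorem. The viscous problem is solved in Section 10.

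\section{Equations of Conical Flow}

Put $n=1/(\gamma-1)>1$ and normalize the cavitation speed to be $1$. The density, the Mach number, and the critical speed are
\[
\hr(q)=(1-q^2)_+^n,\qquad
M^2(q)=-\frac{q\hr'(q)}{\hr(q)}=\frac{2nq^2}{1-q^2},\qquad
q_{cr}=(2n+1)^{-1/2}.
\]
The velocity potential $\Psi(X)$, $X\in\R^3$, satisfies $\dv(\hr(|\nabla\Psi|)\nabla\Psi)=0$. The free stream is $(0,0,q_\infty)$, and $M_\infty=M(q_\infty)\to\infty$ as $q_\infty\to1$. We always assume $q_\infty\ge1/2$.

Let $\vartheta$ be the angle from the positive $X_3$-axis. The body is the cone over a compact set $\mathcal O\subset\{\vartheta\le\beta\}\subset S^2$. We take $S^2\setminus\mathcal O$ connected, filling in any enclosed components. For $\Psi=|X|f(X/|X|)$ the equation becomes
\begin{equation}\label{cone}
\dv_{S^2}(R\,\nabla_{S^2}f)+2Rf=0,\qquad R=(1-f^2-|\nabla_{S^2}f|^2)^n,
\end{equation}
and the free stream is $f_\infty=q_\infty\cos\vartheta$.

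\begin{definition}\label{def}
A locally Lipschitz function $f$ on $S^2\setminus\mathcal O$ is a \emph{conical entropy solution} if:
\begin{enumerate}
\item[(i)] $f^2+|\nabla_{S^2}f|^2\le1$ a.e.;
\item[(ii)] $\int_{S^2\setminus\mathcal O}R\,(\nabla_{S^2}f\cdot\nabla_{S^2}\psi-2f\psi)=0$ for all $\psi\in W^{1,\infty}(S^2\setminus\mathcal O)$;
\item[(iii)] whenever $\nabla_{S^2}f$ has distinct one-sided $L^1$ limits $w^\pm$ at a point, on the sides $\pm\mathbf e$ of a line with unit normal $\mathbf e$, then $(w^+-w^-)\cdot\mathbf e<0$.
\end{enumerate}
\end{definition}

Condition (ii) contains the slip condition, on each face separately in the case of a flat wing. By the Rankine--Hugoniot relation, (iii) says that the density increases when the gas crosses a shock. Our solutions also satisfy the integral entropy inequality \eqref{EI}.

We use the stereographic coordinate $x\in\R^2$, with $|x|=\tan(\vartheta/2)$, in which the metric is $g^2|dx|^2$, $g=2/(1+|x|^2)$. From now on all operators are Euclidean. Write
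\[
f=\sin\phi,\qquad \nabla\phi=g\,q\,e,\qquad e=(\cos\theta,\sin\theta),\qquad e^\perp=(-\sin\theta,\cos\theta).
\]
Then $R=\hr(q)\cos^{2n}\phi$, and \eqref{cone} reads
\begin{equation}\label{plane}
\dv(\hr(q)\nabla\phi)+\hr(q)\,g^2\big(2-(2n+1)q^2\big)\tan\phi=0 .
\end{equation}
We solve it in $\Omega=\{\vartheta<\beta'\}\setminus\mathcal O$, where $1\le g\le2$. On the circle $\Gamma=\{\vartheta=\beta'\}$ the free stream has constant values $\phi_0$, $q_0$, and flux $j$, given by
\[
\sin\phi_0=q_\infty\cos\beta',\qquad
1-q_0^2=\frac{1-q_\infty^2}{\cos^2\phi_0},\qquad j=\hr(q_0)q_0>0 .
\]
Thus $q_0\to1$ and $j\to0$ as $M_\infty\to\infty$.

\section{The Viscous Problem and Its Invariant Region}

Let $\Omega^\e$ be smooth connected domains which increase to $\Omega$ as $\e\to0$ and contain a fixed annulus adjacent to $\Gamma$, depending only on $\beta,\beta'$. Call $\partial\Omega^\e\setminus\Gamma$ the wall, and let $\n$ be the inner normal.

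We treat the density $\rho\in(0,1)$ in \eqref{plane} as a separate unknown. Let $\sigma=(1-\rho^{\gamma-1})^{1/2}$, so that $\rho=\hr(\sigma)$. Let $T(\phi)$ equal $\tan\phi$ until this reaches $1/((2n+1)\e)$, and be constant afterwards. Put $S=g^2(2-(2n+1)q^2)T(\phi)$. For $0<\delta\le\e^8$ consider
\begin{equation}\label{visc}
\begin{cases}
\e\Delta\phi=g^2(q^2-\sigma^2),\\
\dv(\rho\nabla\phi)+\rho S=\delta\Delta\rho
\end{cases}
\qquad\text{in }\Omega^\e,
\end{equation}
with
\begin{equation}\label{bc}
\begin{cases}
\phi=\phi_0,\quad(\rho\nabla\phi-\delta\nabla\rho)\cdot\n=gq\rho_\Gamma&\text{on }\Gamma,\\
\nabla\phi\cdot\n=\nabla\rho\cdot\n=0&\text{on the wall},
\end{cases}
\qquad \rho_\Gamma:=\frac{j}{\max\{q,\frac12\}} .
\end{equation}
The inflow is that of the free stream exactly where $q\ge1/2$ on $\Gamma$.

By the first equation, the second one can be written as
\[
\nabla\phi\cdot\nabla\rho-\delta\Delta\rho=F(x,\rho):=-\rho\Big(S+\frac{g^2(q^2-\sigma^2(\rho))}{\e}\Big).
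\]
Define $\rho^*$ by $\sigma^2(\rho^*)=\e\cos\beta'$. For small $\e$ and $\phi\ge\phi_0$ we have $2T\ge\cos\beta'$ and $(2n+1)T\le1/\e$. Hence, whatever the value of $q$,
\begin{equation}\label{inv}
F(x,0)=0\ge F(x,\rho^*).
\end{equation}
So $[0,\rho^*]$ is an invariant region. We prove in Section 10 that, if $2j\le\rho^*$, there is a solution with $\phi\in C^3(\overline{\Omega^\e})$, $\rho\in W^{2,p}(\Omega^\e)$ for all $p<\infty$, and $0<\rho\le\rho^*$ on $\overline{\Omega^\e}$. Only such solutions are considered.

\begin{proposition}\label{basic}
There is $C=C(\beta,\beta')$ such that, for small $\e$:
\begin{enumerate}
\item[(i)] $\phi>\phi_0$ in $\Omega^\e$, and $\nabla\phi=gq\n\ne0$ on $\Gamma$;
\item[(ii)] $\Delta\phi<0$ at every critical point of $\phi$;
\item[(iii)] $|\nabla\phi|+\e^{1/2}[\nabla\phi]_{C^{1/2}}\le C$ at distance at least $\e$ from the wall;
\item[(iv)] $\int_{\Omega^\e}|\nabla\phi|^2\le C$.
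\end{enumerate}
\end{proposition}

\begin{proof}
The function $w=e^{-(\phi-\phi_0)/\e}$ solves $\e^2\Delta w=g^2\sigma^2w$, with $w=1$ on $\Gamma$. The maximum principle gives (i). After dilation by $1/\e$ the coefficient is bounded. Boundary estimates then bound $w$ in $C^{1,1/2}$ near $\Gamma$, so that $w\ge1/2$ in a collar of fixed width. Elsewhere, Harnack's inequality and interior estimates bound the local $C^{1,1/2}$ norm of $w$ by $Cw$. This proves (iii). Part (ii) follows from $\sigma>0$. Finally, $\int g^2(q^2-\sigma^2)=-\e\int_\Gamma gq\le0$ gives (iv).
\end{proof}

For Lipschitz $\eta$ the mass equation gives
\begin{equation}\label{weak}
\int_{\Omega^\e}\big(\rho S\eta-(\rho\nabla\phi-\delta\nabla\rho)\cdot\nabla\eta\big)=\int_\Gamma gq\rho_\Gamma\eta .
\end{equation}
Let $I(\phi)=\exp(-(2n+1)\int_0^\phi T)$. The choice $\eta=I(\phi)\psi$ yields
\begin{equation}\label{mass}
\int_{\Omega^\e}I\rho\,(2g^2T\psi-\nabla\phi\cdot\nabla\psi)
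=I(\phi_0)\int_\Gamma gq\rho_\Gamma\psi-\delta\int_{\Omega^\e}\nabla\rho\cdot\nabla(I\psi).
\end{equation}
As $\e\to0$, the functions $I$ and $TI$ converge uniformly to $\cos^{2n+1}\phi$ and $\sin\phi\cos^{2n}\phi$, both extended by zero for $\phi\ge\pi/2$.

\section{Entropy Dissipation via the Gauss--Bonnet Formula}

Define $h(\rho)=\rho\int_\rho^1t^{-2}\log\sigma(t)\,dt$. Then
\[
\rho h'-h=-\log\sigma,\quad h''=\frac{(\gamma-1)\rho^{\gamma-3}}{2\sigma^2},\quad
-C\rho^{\gamma-1}\le h\le0,\quad 1+|h'|^2\le Ch''.
\]
Multiplying the mass equation by $h'(\rho)$, we get
\begin{equation}\label{heq}
\dv(h\nabla\phi-\delta\nabla h)=\log\sigma\,\Delta\phi-\rho h'S-\delta h''|\nabla\rho|^2 .
\end{equation}
On $\Gamma$, by \eqref{bc} and convexity,
\begin{equation}\label{hbc}
(h\nabla\phi-\delta\nabla h)\cdot\n=gq\big(h(\rho)+h'(\rho)(\rho_\Gamma-\rho)\big)\le gq\,h(\rho_\Gamma)\le0 .
\end{equation}
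Since $|\Delta\phi|+|S|\le C(1+q^2)/\e$ and $|\log\sigma|\le C/\e$, integration of \eqref{heq} gives
\begin{equation}\label{small}
\|\delta\sqrt{h''}\,\nabla\rho\|_{L^2(\Omega^\e)}\le C\sqrt\delta/\e\le C\e^3 .
\end{equation}

Next put
\begin{align*}
G&=(\log q-1-h(\rho))\nabla\phi,&
\K[\phi]&=|\nabla\phi|\dv e=\nabla^2\phi(e^\perp,e^\perp),\\
\D&=\frac{g^2}{\e}(q^2-\sigma^2)\log\frac q\sigma\ \ge0,&
\Sigma&=(h-\log\sigma)S-\nabla\log g\cdot\nabla\phi .
\end{align*}
Near a critical point some $\phi_{x_ix_i}$ is nonzero, by Proposition \ref{basic}(ii). So the critical set has measure zero and $\log q\in L^p_{loc}$ for all $p<\infty$. From \eqref{heq} we obtain
\begin{equation}\label{ent}
\dv(G+\delta\nabla h)+\K[\phi]=\D+\delta h''|\nabla\rho|^2+\Sigma .
\end{equation}
Where $q\le C$, we have
\begin{equation}\label{elem}
(q-\sigma)^2\le\e\D,\qquad \e|\Delta\phi|^2\le C\D,\qquad
\Sigma\ge-C(1+T)(1+\e\D).
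\end{equation}
The last inequality uses $q^2|\log\sigma|\le C(1+\e\D)$, which is checked separately for $q\le2\sigma$ and $q>2\sigma$.

If $\theta$ has a smooth branch, then $\K[\phi]=\dv(\theta\nabla^\perp\phi)$, and $G+\theta\nabla^\perp\phi$ is the entropy pair of \cite{OHW,CSW}. We have neither a branch nor a bound for $\theta$, and we use the following formula instead. For a disc $B$ of radius $r$, let $t_0=\min_{\overline B}\phi$, and let $N(t)$ be the number of components of $B\cap\{\phi>t\}$. Let $\alpha\in[0,\pi]$ be the angle between $\nabla\phi$ and the outer normal of $\partial B$. Define
\[
P_B(\phi)=\int_{t_0}^\infty N(t)\,dt,\qquad
\mathcal T_B(\phi)=\int_{\partial B}\Big((\pi-\alpha)|\nabla\phi|\sin\alpha+\frac{\phi-t_0}{r}\Big)-2\pi P_B(\phi).
\]

\begin{lemma}\label{GB}
Let $\phi$ be $C^3$ near $\overline B$, with $\Delta\phi<0$ at its critical points. Then $\int_B\K[\phi]=\mathcal T_B(\phi)$. In particular,
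\[
\int_B\K[\phi]+2\pi P_B(\phi)\le Cr\sup_B|\nabla\phi| .
\]
\end{lemma}

\begin{proof}
Almost every $t$ is a regular value of $\phi$ and of $\phi|_{\partial B}$. The components of $B\cap\{\phi>t\}$ are then discs, because a hole would contain a local minimum. Their exterior angles are $\pi-\alpha$. The Gauss--Bonnet formula gives
\[
2\pi N(t)=-\int_{B\cap\{\phi=t\}}\dv e+\frac{|\partial B\cap\{\phi>t\}|}{r}+\sum_{\partial B\cap\{\phi=t\}}(\pi-\alpha).
\]
Integrate over $t>t_0$ and use the coarea formula.
\end{proof}

\begin{proposition}\label{diss}
Let $\overline{B_{4r}}\subset\Omega$, and suppose $\phi\le\pi/2-c$ there, with $c>0$. For small $\e$,
\[
\int_{B_{2r}}\big(\D+\delta h''|\nabla\rho|^2+\e|\nabla^2\phi|^2\big)\le C,
\qquad \max_{r\le r'\le2r}\int_{B_{r'}}\K[\phi]\ge-C,
\]
with $C$ independent of $\e$ and $\delta$.
\end{proposition}

\begin{proof}
Test \eqref{ent} with a nonincreasing radial cutoff $\zeta$, equal to $1$ on $B_{3r}$. It is an average of characteristic functions of discs, so $\int\zeta\K[\phi]\le C$ by Lemma \ref{GB}. Since $G$ is bounded, \eqref{small} and \eqref{elem} bound the first two terms on $B_{3r}$. The third is bounded by \eqref{elem} and the interior $H^2$ estimate. For a radial cutoff between $B_r$ and $B_{2r}$, \eqref{ent} gives $\int\zeta\K[\phi]\ge-C$, which is the last claim.
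\end{proof}

\section{The Inflow Condition and Attachment of the Shock}

If the shock detached, it would be pushed against $\Gamma$ and mass would be lost there. We exclude this for small $j$.

\begin{theorem}\label{attach}
There are $j_0,\e_0>0$, depending only on $\gamma,\beta,\beta'$, such that $q\ge1/2$ on $\Gamma$ whenever $j\le j_0$ and $\e\le\e_0$.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of solutions with $j,\e\to0$, each having a point of $\Gamma$ where $q<1/2$. Take this point as origin and $\n$ as the direction $e_1$ of the $x_1$-axis, and dilate by a constant so that $g=1$ on $\Gamma$. By Proposition \ref{basic}, $\phi_0\le\phi\le(\pi-\beta')/2$ in a fixed collar $\mathcal A$ of $\Gamma$. Hence \eqref{mass} with $\psi=1$ and \eqref{small} give
\begin{equation}\label{collar}
\int_{\mathcal A}\rho\le C(j+\e).
\end{equation}

Given lengths $\ell\to0$ with $\ell\ge\e$, the \emph{blow-up at scale $\ell$} replaces $x$, $\phi-\phi_0$, $\e$, $\delta$ by their quotients by $\ell$. In Steps 1--3 we denote the new quantities by $x,\phi,\e',\delta'$. The domains tend to the half-plane $\{x_1>0\}$. On bounded sets $\nabla\phi$ is bounded, $g\to1$ in $C^1$, $S\to0$, $\Sigma\ge-o(1)(1+\D)$, and $\delta'\sqrt{h''}\nabla\rho\to0$ in $L^2$.

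\medskip
\noindent\emph{Step 1: In every blow-up, $\rho q^2\to0$ in $L^1$ on bounded sets.}
Use $\eta=\chi^2(t-\phi)_+$ in \eqref{weak}, where $t>0$ and $\chi\in C_c^\infty(\R^2)$. Since $q\rho_\Gamma\le j$ and $\rho\le1$, we get
\[
\limsup\int_{\{\phi<t\}}\chi^2\rho|\nabla\phi|^2\le4t^2\int|\nabla\chi|^2 .
\]
In the plane the right side can be made arbitrarily small with $\chi=1$ on a given disc.

\medskip
\noindent\emph{Step 2: A relative entropy estimate.}
Let $\ell\ge L_0\e$, where $L_0$ is a large constant fixed below. Assume that the blow-up satisfies one of the conditions
\begin{enumerate}
\item[(a)] $\rho\to0$ in $L^1$ on bounded sets;
\item[(b)] $\limsup\,\sup_{|x|\le t}|\phi-x_1|\le t/4$ for every $t\ge1$.
\end{enumerate}
Put $\Lambda(q)=q\log q-q+1\ge0$ and take $\theta\in(-\pi,\pi]$. We claim that, on bounded sets,
\begin{equation}\label{rel}
\int\big(\D+q(1-\cos\theta)\big)+\int_\Gamma\Lambda(q)\to0 .
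\end{equation}

Let $d=|x_2|+\iota x_1$, with $\iota=1$ in case (a) and $\iota=0$ in case (b). For a small constant $c_0$ and a large number $N$, set
\[
\zeta=(e^{-\phi-c_0d}-e^{-N})_+,\qquad \zeta_1=e^{-\phi-c_0d}\,1_{\{\zeta>0\}} .
\]
In both cases $\zeta$ eventually vanishes on the line $x_1=2N/c_0$, and we redefine it as zero beyond this line. Then $\nabla\zeta=-\zeta_1(\nabla\phi+c_0\nabla d)$, and the support of $\zeta$ has area at most $CN^2$.

Consider $t,L>0$ with $t+c_0L<N$. For almost all of them, the part of $\{\phi=t\}$ in $\{d<L,\ x_1<2N/c_0\}$ consists of closed curves and of simple arcs with ends on $\{d=L\}$. Orient them by $e^\perp$, so that $\int\dv e$ is their turning. A closed curve turns by $-2\pi$, since $\phi$ has no local minimum. To an arc we apply Hopf's theorem on turning tangents, after closing it along the boundary of the convex set just named. Its turning is bounded by an absolute constant. If $|\theta|\le\pi/8$ at both ends, the arc enters in $\{x_2<0\}$, leaves in $\{x_2>0\}$, and turns by exactly the difference of the end values of $\theta$. Multiply by $c_0e^{-t-c_0L}$ and integrate in $t$ and $L$. The coarea formula gives
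\[
\int\zeta\K[\phi]\le c_0\int\zeta_1|\nabla\phi|\big(\theta\,e^\perp\cdot\nabla d+C1_{\{|\theta|>\pi/8\}}\big).
\]

Now add the constant vector $e_1$ to $G$ in \eqref{ent} and test with $\zeta$. Up to uniformly small errors,
\begin{align*}
(G+e_1)\cdot\nabla\phi&=-q(1-\cos\theta)+q\Lambda-q^2h,\\
G+e_1+q\theta e^\perp&=q(e_1-e+\theta e^\perp)+q\log q\,(e-e_1)-qhe+\Lambda e_1 .
\end{align*}
Here $|e_1-e+\theta e^\perp|+|e-e_1|^2\le C(1-\cos\theta)$. Fixing $c_0$ small and using \eqref{hbc}, we obtain
\[
\frac12\int\zeta\D+\frac12\int\zeta_1q(1-\cos\theta)+\int_\Gamma\zeta\Lambda
\le C\int\zeta_1\mathcal R+o(1),
\]
where $\mathcal R=q\Lambda+q\log^2q+q|h|+\iota\Lambda$. This function is bounded, and
\[
\mathcal R\le C\big((1-q)^2+\rho^{\gamma-1}\big)\le C\e'\D+C\rho^{\gamma-1}.
\]
If $\iota=0$, also $\mathcal R\le C\sqrt q$. By (a), or by Step 1 in case (b), $\mathcal R\le C\e'\D$ up to a term tending to zero in $L^1$. Since $\zeta_1\le\zeta+e^{-N}$,
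\[
C\int\zeta_1\mathcal R\le\frac{C}{L_0}\int\zeta\D+CN^2e^{-N}+o(1).
\]
Fix $L_0$ so that the first term is absorbed. Letting $N\to\infty$ proves \eqref{rel}.

\medskip
\noindent\emph{Step 3: Under the same assumptions, $\phi\to x_1$ uniformly on bounded sets.}
By \eqref{rel} it suffices to show that $q\to1$ in measure. We know that $q-\sigma\to0$, which settles case (a). In case (b), Step 1 gives $\operatorname{dist}(q,\{0,1\})\to0$ in measure. Let $p(q)=\int_q^1t\hr(t)\,dt$. The mass equation implies the momentum balance
\[
\nabla(g^2p(q))=-\dv(\rho\nabla\phi\otimes\nabla\phi)+g^2(\rho-\hr(q))q\nabla q+\delta'\Delta\rho\,\nabla\phi+o(1).
\]
On compact subsets of the half-plane, \eqref{elem} and \eqref{rel} give $\e'\int|\nabla^2\phi|^2\le C$. As $|\rho-\hr(q)|^2\le C\e'\D$, the second term on the right tends to zero in $L^1$. The third equals $\dv(\delta'\nabla\phi\otimes\nabla\rho)-\delta'\nabla^2\phi\,\nabla\rho$ and is negligible by \eqref{small}. With Step 1, we conclude that $\nabla(g^2p(q))\to0$ in $W^{-1,3/2}_{loc}$.

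We now use Ne\v cas's inequality \cite{Ne} on discs: $\|v-\bar v\|_{L^{3/2}}\le C\|\nabla v\|_{W^{-1,3/2}}$, where $\bar v$ is the mean of $v$. It shows that every subsequence has a further one along which $p(q)$ tends to a constant. So $q\to0$ or $q\to1$ in measure. The first alternative gives $\phi\to0$, contrary to (b).

\medskip
\noindent\emph{Step 4: Descent through the scales.}
In the variables before the blow-up, let
\[
E(\ell)=\ell^{-1}\sup_{|x|\le\ell}|\phi-\phi_0-x_1|,\qquad \ell_*=(j+\e)^{1/4}.
\]
By \eqref{collar}, (a) holds at all scales $\ell\in[\ell_*,\sqrt{\ell_*}]$, so $E\to0$ uniformly there. Let $\ell$ be the least number in $[L_0\e,\ell_*]$ such that $E\le1/4$ on $[\ell,\sqrt{\ell_*}]$. Then (b) holds at scale $\ell$, and $E(\ell)\to0$. Since $E$ is continuous, eventually $\ell=L_0\e$. At this scale $q$ is equicontinuous, by Proposition \ref{basic}(iii). The boundary term in \eqref{rel} then forces $q(0)\to1$, a contradiction.
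\end{proof}

\section{Entropy Generators at Stagnation and Cavitation}

Define $s$ by $ds=\hr\,dq/q$ and $s(q_{cr})=0$, and let $s_*=s(1)<\infty$. The Loewner--Morawetz relation (see \cite{CSW,M95}) associates the entropy pair $Q=-\hr qH_s\,e+qH_\theta\,e^\perp$ with each solution of
\[
H_{ss}+\kappa H_{\theta\theta}=0,\qquad
\kappa=\frac{1-M^2}{\hr^2}=\frac{1-(2n+1)q^2}{(1-q^2)^{2n+1}} .
\]
One checks that $\kappa\le1$ and $\kappa_s<0$. Let $y=\int_0^{\max\{s,0\}}\sqrt{|\kappa|}\,ds$, and let $Y<\infty$ be its value at $q=1$. In the supersonic region, $\theta\pm y$ are the Riemann invariants.

Separation of variables gives
\begin{equation}\label{ode}
Q=qe^{\lambda\theta}(-z\,e+u\,e^\perp),\qquad
qu'=\lambda z,\quad qz'=-M^2m-\lambda u,\quad m:=z-\lambda u .
\end{equation}
With $v=z/\hr$, the system is $u_s=\lambda v$, $v_s=-\lambda\kappa u$. For $0<q_1<q<1$,
\begin{equation}\label{mint}
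m(q)=\frac{\hr(q)}{\hr(q_1)}m(q_1)-\lambda\int_{q_1}^q\frac{\hr(q)}{\hr(t)}\big((1+\lambda^2)u+\lambda m\big)\frac{dt}{t}.
\end{equation}
By Gronwall's inequality every solution is bounded near $q=1$. Since $n>1$, \eqref{mint} then gives
\begin{equation}\label{mvac}
|m|\le C(1-q)\qquad\text{near }q=1 .
\end{equation}
So $u,z$ are Lipschitz up to $q=1$, locally uniformly in $\lambda$, and $z(1)=\lambda u(1)$.

Let $\lambda=ik$. The point $q=0$ is a regular singular point with exponents $\pm k$, and the coefficients are analytic in $q^2$. For $\operatorname{Re}k>-1$ the Frobenius series gives a solution whose entropy pair, in the frame $(e,e^\perp)$, is
\[
Q_k=qe^{k\xi}Z(k,q),\qquad \xi=\log q+i\theta,\qquad Z(k,0)=(i,1).
\]
Here $Z=q^{-k}(-z,u)$ is holomorphic in $k$ with values in $C([0,1];\mathbb C^2)$. In particular $Q_0=i\hr qe+qe^\perp$.

Write $X\times X'=X_1X_2'-X_2X_1'$ and $\N(X)=\frac1{2i}X\times\overline X$. Both are invariant under rotations.

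\begin{lemma}\label{coer}
For each $\lambda\in\R$ there are $k_1,\eta,c>0$, valid also for nearby $\lambda$, such that
\[
\N(Z(-i\lambda,q))-\eta\,q^{2k_1}\N(Z(k_1-i\lambda,q))\ge c\qquad\text{for }0\le q\le1 .
\]
\end{lemma}

\begin{proof}
For real $\lambda$ the Wronskian $u\bar v-\bar uv$ is constant, so the first term equals $\hr(q)$. Also $\N(Z(k,1))=-|Z_2(k,1)|^2\operatorname{Re}k$. The zeros of $Z_2(\cdot,1)$ are isolated, because $Z_2(0,1)=1$. Choose $k_1$ so that $k_1-i\lambda$ is not a zero, and then choose $\eta$ small.
\end{proof}

We also need real generators with a large parameter. Fix $s_1\in[0,s_*)$, and put $y_1=y(s_1)$ and $\omega_1=\sqrt{|\kappa(s_1)|}$. For large $\lambda$ and for $\lambda'$ near $\lambda$, solve \eqref{ode} with parameter $\lambda'$ and
\begin{equation}\label{data}
u=1,\qquad v=\lambda'-\lambda-\omega_1\qquad\text{at }s=s_1 .
\end{equation}
A dot denotes $\partial_{\lambda'}$. At $\lambda'=\lambda$, put $J=u\dot z-z\dot u$.

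\begin{lemma}\label{real}
For $0<q\le1$ we have $J>0$ and
\begin{equation}\label{upper}
|u|+|z|+|\dot u|+|\dot z|\le\lambda^Cq^{-1/2}e^{\lambda|y-y_1|},
\end{equation}
with $C$ independent of $q$ and $\lambda$. For each $q$, the quantity $\liminf_{\lambda\to\infty}(2\lambda)^{-1}\log J$ is at least $y_1-y$. If $s_1=0$, it is at least $y$.
\end{lemma}

\begin{proof}
Differentiation gives $(J/\hr)_s=-(\kappa u^2+v^2)$ and $(J/\hr)_{ss}=-\kappa_su^2$. By \eqref{data},
\begin{equation}\label{J}
\frac J{\hr}=1+\int_{s_1}^s(s-t)|\kappa_s(t)|u^2(t)\,dt\ge1\qquad(s<s_*).
\end{equation}
At $q=1$ we have $z=\lambda'u$, so $J=u^2$.

For $s\ge0$, $u_{ss}=\lambda^2|\kappa|u$. Move from $s_1$ towards $0$, or, if $s_1=0$, towards $s_*$. Then $u$ increases, and across an interval of length $l$ it gains at least the factor $\cosh(\lambda l\min\sqrt{|\kappa|})$. Fine partitions give $u\ge e^{\lambda(|y-y_1|-o(1))}$ on these ranges. Together with \eqref{J}, this proves the lower bounds, except when $s_1>0$ and $q=1$. In that case use
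\[
(v+\omega_1u)_s=\lambda(|\kappa|-\omega_1^2)u+\lambda\omega_1(v+\omega_1u).
\]
It shows that $u>0$ and $v\ge-\omega_1u$ for $s\ge s_1$. Hence $u|_{q=1}\ge e^{-\lambda\omega_1(s_*-s_1)}\ge e^{-\lambda(Y-y_1)}$.

For \eqref{upper}, let $\lambda'$ be complex with $|\lambda'-\lambda|\le1/4$. Put $\Theta^2=|\kappa|+\lambda^{-4}$ and $\mathcal E=|v|^2+\Theta^2|u|^2$. Then
\[
|(\log\mathcal E)_s|\le|(\log\Theta^2)_s|+|\Theta^2\lambda'-\kappa\overline{\lambda'}|/\Theta .
\]
The last term is at most $2|\lambda'|\Theta$ for $s>0$, and at most $1$ for $s<0$, where $|s|\le\log(1/q)$. The variation of $\log\Theta^2$ on $\{q\le1-\lambda^{-3}\}$ is $O(\log\lambda)$. This bounds $u$ and $z$ there. On the remaining interval, \eqref{mint} and Gronwall's inequality cost only a bounded factor in $|u|+|m|$. Cauchy's estimate bounds $\dot u$ and $\dot z$.
\end{proof}

\section{$H^{-1}$ Compactness for a Multivalued Flow Angle}

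For noninteger $k$, the pair $Q_k$ requires a branch of $\theta$. As $|Q_k|\le Cq$, the cost of a cut is its length weighted by the speed.

\begin{lemma}\label{cut}
Let $\phi$ be as in Lemma \ref{GB}, with $r\le1$ and $|\nabla\phi|<L$ near $\overline B$. For each $\eta>0$ there are a continuous field $V$ and a finite union $\mathcal C$ of compact rectifiable arcs such that $|V-\nabla\phi|\le\eta$ on $B$, the field $V$ is nonzero and has a continuous argument on $B\setminus\mathcal C$, and
\[
\int_{\mathcal C}|V|\le CL-\frac1{2\pi}\int_B\K[\phi].
\]
\end{lemma}

\begin{proof}
Center $B$ at $0$. For small $t$, consider $\phi-\frac Lt(|x|-r)_+^2$ on $B'=B_{r+t}$. Its gradient points inward on $\partial B'$. Its Laplacian is bounded above by a negative constant near its critical set, and its Hessian has integral at most $CL$ over $B'\setminus B$. Mollify it and make a small perturbation in $C^2$. We get a Morse function $\psi$ with distinct critical values, with inward gradient on $\partial B'$, and with $\Delta\psi<0$ at its critical points. Moreover $V=\nabla\psi$ is within $\eta$ of $\nabla\phi$ on $B$, and $\int_{B'}\K[\psi]\ge\int_B\K[\phi]-CL$ by dominated convergence.

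From each saddle follow the two ascending separatrices. When another saddle is met, continue along one of its ascending separatrices. Both paths end at maxima. This defines a graph whose vertices are the maxima and whose edges are the saddles.

A cycle in this graph would give a closed curve which passes once through its lowest saddle and otherwise stays at higher levels. It would separate the two descending sectors of that saddle, and so enclose a local minimum. Thus there is no cycle. By the Poincar\'e--Hopf theorem there is one more maximum than there are saddles, so the graph is a tree.

Root the tree at the highest maximum. Match each saddle with the end of its edge farther from the root, and put the corresponding ascending path into $\mathcal C$. Along such a path $\int|V|$ is the increment of $\psi$. By Poincar\'e--Hopf again, $N(t)$ is the number of maxima minus the number of saddles above the level $t$. So the total weight of the paths is
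\[
\sum_{\text{maxima}\ne\text{root}}\psi-\sum_{\text{saddles}}\psi
=\int_{\min\psi}^{\max\psi}(N(t)-1)\,dt\le P_{B'}(\psi),
\]
which is estimated by Lemma \ref{GB}. Add to $\mathcal C$ a segment from the root to $\partial B'$. A closed curve in $B\setminus\mathcal C$ winds equally around matched points, which have opposite indices, and does not wind around the root. Hence $V$ has degree zero along it.
\end{proof}

\begin{proposition}\label{H-1}
Let $\e\to0$ along a sequence. One can choose $\delta=\delta(\e)$ and solutions $(\phi^\e,\rho^\e)$ with the following property. Let $B_r$ be a disc with rational center and radius on which the hypotheses of Proposition \ref{diss} hold for small $\e$. Then there are measurable arguments $\theta^\e$ of $\nabla\phi^\e$ on $B_r$ such that, for every $k\ge0$,
\[
\dv\big(gQ_k(\sigma^\e,\theta^\e)\big)\quad\text{is relatively compact in }H^{-1}_{loc}(B_r).
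\]
\end{proposition}

\begin{proof}
\emph{Step 1: Cutoffs and the choice of $\delta$.}
Enumerate the discs, and for the $i$th value of $\e$ consider those among the first $i$ for which $\overline{B_{4r}}\subset\Omega^\e$. Put $\eta=\frac18e^{-2/\e}$. For fixed $\e$, the elliptic estimates for $w$ give a sequence $\delta\to0$ along which the solutions $\phi$ are within $\eta$ of each other in $C^1$ on these enlarged discs. Let $\phi_1$ be the first of them. Apply Lemma \ref{cut} to $\phi_1$ on the disc $B_{r'}$ which attains the maximum in Proposition \ref{diss}. Set
\[
\chi=\min\{1,(2+\e\log|\nabla\phi_1|)_+\}\cdot\min\{1,(t^{-1}\operatorname{dist}(\cdot,\mathcal C)-1)_+\}.
\]
On the support of $\chi$ we have $|\nabla\phi_1|\ge8\eta$. Hence, for every $\phi$ in the sequence, $\nabla\phi$ has a continuous argument $\theta$ there, and $|\nabla\phi|\le2\min\{|V|,|\nabla\phi_1|\}$. Elsewhere choose $\theta$ measurably. If the hypotheses of Proposition \ref{diss} hold and $t$ is small, then
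\begin{equation}\label{chi}
\int_{B_r}|\nabla\phi||\nabla\chi|\le2\e\int_{B_r}|\nabla^2\phi_1|+C\int_{\mathcal C}|V|+1\le C,
\qquad\int_{B_r}(1-\chi)|\nabla\phi|\le\e .
\end{equation}
The $L^2$ norms of $\nabla\chi$ and $\chi\nabla\theta$ are bounded independently of $\delta$. By \eqref{small} we can fix $\delta$ so small that
\begin{equation}\label{delta}
\int_{B_r}\delta\sqrt{h''}|\nabla\rho|\,(|\nabla\chi|+\chi|\nabla\theta|)\le1 .
\end{equation}

\noindent\emph{Step 2: The entropy identity.}
Let $\lambda=ik$, and let $u,z$ belong to $Q_k$. Define $b(q)=\int_0^{\min\{q,1\}}M^2m\,dt/t$, which is Lipschitz by \eqref{mvac}. Then $A=-z-b$ satisfies
\[
qA'=\lambda u,\qquad qu'=-\lambda(A+b),
\]
and we continue $A,u$ to $q>1$ by this system. Put $\Pi=A+\lambda u$, so that $|q\Pi'|\le C$ for bounded $q$. The function $\tilde b(\rho)=b(\sigma(\rho))$ satisfies
\[
\rho\tilde b'=-m(\sigma),\qquad\tilde b-\rho\tilde b'=-\Pi(\sigma),\qquad|\tilde b'|^2+|\tilde b''|\le Ch''.
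\]
Let $\mathcal Q=e^{\lambda\theta}\big((A(q)+b(\sigma))\nabla\phi+u(q)\nabla^\perp\phi\big)$. We have
\[
\nabla\theta=\frac{\nabla^2\phi\,e^\perp}{|\nabla\phi|},\qquad
\nabla\log q=\frac{\nabla^2\phi\,e}{|\nabla\phi|}-\nabla\log g .
\]
With the mass equation, these give
\[
e^{-\lambda\theta}\dv\mathcal Q
=(\Pi(q)-\Pi(\sigma))\Delta\phi+\lambda(b(\sigma)-b(q))\nabla^2\phi(e,e^\perp)
+\delta\Delta\tilde b-\delta\tilde b''|\nabla\rho|^2+O(1).
\]
The first term is at most $C|\log(q/\sigma)||\Delta\phi|=C\D$ in absolute value. The second is at most $C(\D+\e|\nabla^2\phi|^2)$. By Proposition \ref{diss}, \eqref{chi}, and \eqref{delta},
\[
\dv\big(\chi\mathcal Q-\delta\chi e^{\lambda\theta}\nabla\tilde b\big)\quad\text{is bounded in }L^1(B_r).
\]
Moreover $\chi\mathcal Q$ is bounded, $\delta\nabla\tilde b\to0$ in $L^2$, and $\chi\mathcal Q-gQ_k(\sigma,\theta)\to0$ in $L^2$. We conclude by Murat's lemma \cite{Mu}: a sequence bounded in $W^{-1,\infty}$, which is the sum of one bounded in $L^1$ and one compact in $H^{-1}$, is compact in $H^{-1}_{loc}$.
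\end{proof}

\section{Reduction of the Young Measure}

The angles $\theta^\e$ may be unbounded. We regard them as elements of the compact metrizable group $\mathbb S$ of characters $\varsigma:\mathbb Q\to S^1$, identifying $\theta\in\R$ with $k\mapsto e^{ik\theta}$. For rational $k\ge0$, $Q_k$ extends continuously to $[0,1]\times\mathbb S$, and so does $qe$.

\begin{theorem}\label{reduce}
Let $\nu$ be a probability measure on $[0,1]\times\mathbb S$ such that
\begin{equation}\label{comm}
\langle\nu,Q\times Q'\rangle=\langle\nu,Q\rangle\times\langle\nu,Q'\rangle
\end{equation}
for all $Q,Q'\in\{Q_k,\overline{Q_k}:k\in\mathbb Q,\ k\ge0\}$. Then $qe$ is constant $\nu$-a.e.
\end{theorem}

\begin{proof}
The relation extends to the closed span of these pairs in $L^2(\nu)$.

\medskip
\noindent\emph{Step 1: Reduction to real angles.}
For $\varsigma\in\mathbb S$ write $\varsigma(1/l!)=e^{i\theta_l/l!}$ with $\theta_l\in(-\pi l!,\pi l!]$. Since $\theta_{l+1}\equiv\theta_l$ modulo $2\pi l!$, either $\theta_l$ is eventually a constant $\theta$, in which case $\varsigma=\theta\in\R$, or $|\theta_l|\to\infty$. Riemann sums in the first case and summation by parts in the second give, for $\psi\in C_c^1(0,\infty)$,
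\begin{equation}\label{avg}
\frac1{l!}\sum_{k\in\mathbb N/l!}\psi(k)\varsigma(k)\longrightarrow
\begin{cases}\int\psi(k)e^{ik\theta}dk,&\varsigma=\theta\in\R,\\0,&\varsigma\notin\R.\end{cases}
\end{equation}

Suppose that $\nu|_{\{q>0\}}$ gives no mass to any coset of $\R$. Average \eqref{comm} for $(Q_k,\overline{Q_k})$ as in \eqref{avg}. Written as a double integral, the right side tends to zero. Hence $\langle\nu,q^{2+2k}\N(Z(k,q))\rangle=0$ for all $k\ge0$. Lemma \ref{coer} with $\lambda=0$ gives $q=0$ a.e., and we are done.

Otherwise some coset $\varsigma_0\R$ has positive mass, and we may assume $\varsigma_0(1)=1$. Identify the restriction of $\nu$ to $(0,1]\times\varsigma_0\R$ with a measure $\mu$ on $(0,1]\times\R$. Average $\overline{\varsigma_0(k)}Q_k$ as in \eqref{avg}, and then let $\psi$ tend to a Dirac mass. By bounded convergence, \eqref{comm} holds with $\mu$ in place of $\nu$ on the space
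\[
\mathcal V=\text{closed span in $L^2(\mu)$ of }\{Q_k,\overline{Q_k}:k\ge0\}.
\]
The mass $|\mu|$ lies in $(0,1]$. It remains to prove that $\mu$ is a unit Dirac mass.

\medskip
\noindent\emph{Step 2: Exponential moments.}
Call $\lambda\in\R$ \emph{good} if $\omega:=qe^{\lambda\theta}\in L^2(\mu)$ and $Q_{t-i\lambda}\in\mathcal V$ for all $t\ge0$. Then $0$ is good. We claim that, for good $\lambda$,
\begin{equation}\label{mom}
\int\omega^2e^{2a|\xi|}\,d\mu<\infty ,
\end{equation}
with $a\in(0,1)$ uniform for $\lambda$ in bounded sets.

With $k_1,\eta$ from Lemma \ref{coer}, put
\[
\mathbf Z(t)=\big(Z(t-i\lambda,q),\ e^{k_1\xi}Z(t+k_1-i\lambda,q)\big),\qquad
\widetilde\N(X,X')=\N(X)-\eta\N(X').
\]
Then $\widetilde\N(\mathbf Z(0))\ge c$, and $qe^{(t-i\lambda)\xi}\mathbf Z(t)\in\mathcal V\times\mathcal V$ for $t\ge0$. Let $\mathbf X$ be the $l$th forward difference quotient of this curve at $t=0$, with step $\tau\le1/l$. By \eqref{comm},
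\begin{equation}\label{rev}
\int\widetilde\N(\mathbf X)\,d\mu\le C\Big(\int|\mathbf X|\,d\mu\Big)^2 .
\end{equation}
Let $\xi_\tau=(e^{\tau\xi}-1)/\tau$. Since $\operatorname{Re}\xi\le0$, we have $|\xi_\tau|\le\min\{|\xi|,2/\tau\}$. The product rule for difference quotients $\Delta_\tau$ and Cauchy's estimates give
\[
\mathbf X=qe^{-i\lambda\xi}\sum_{p=0}^l\binom lp\xi_\tau^{\,l-p}e^{p\tau\xi}\Delta_\tau^p\mathbf Z(0),
\qquad\binom lp|\Delta_\tau^p\mathbf Z(0)|\le C(2l)^p .
\]
Choose $L\ge4$ large, depending only on $c$ and $C$. On $E=\{|\xi_\tau|>Ll\}$ the term $p=0$ dominates, so
\[
\widetilde\N(\mathbf X)\ge\tfrac c2\,\omega^2|\xi_\tau|^{2l},\qquad|\mathbf X|\le C\omega|\xi_\tau|^l .
\]
Off $E$ we have $|\mathbf X|\le C\omega(Ll)^l$. By \eqref{rev} and the Cauchy--Schwarz inequality, the finite number $W=\int_E\omega^2|\xi_\tau|^{2l}d\mu$ satisfies
\[
W\le C\mu(\{|\xi|>Ll\})\,W+C(Ll)^{2l}\int\omega^2d\mu .
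\]
For large $l$ the first term is absorbed. Letting $\tau\to0$, we get $\int\omega^2|\xi|^{2l}d\mu\le C(Ll)^{2l}\int\omega^2d\mu$. Summation gives \eqref{mom} with $a=1/(4L)$.

By \eqref{mom}, $k\mapsto Q_k$ is holomorphic with values in $L^2(\mu)$ within distance $a$ of the half-line $-i\lambda+[0,\infty)$. By the identity theorem its values lie in $\mathcal V$. So all numbers within $a$ of $\lambda$ are good, and hence every real $\lambda$ is good.

For real $\lambda$, the solutions of \eqref{ode} belonging to $Q_{-i\lambda}$ and $\overline{Q_{-i\lambda}}$ are independent, by the Wronskian computation in Lemma \ref{coer}. Therefore $\mathcal V$ contains all pairs \eqref{ode} with real $\lambda$, and the derivatives in $\lambda$ of smooth families of them. Also $\int q(1+\theta^2)\,d\mu<\infty$, by \eqref{mom} for $\lambda=0$.

\medskip
\noindent\emph{Step 3: The Riemann invariants are constant.}
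Let $X_1=qe^{\lambda'\theta}(-ze+ue^\perp)$ be the family \eqref{data} with $s_1=0$. Let $X_3=qe^{-\lambda'\theta}(\tilde ze+\tilde ue^\perp)$, where $(\tilde u,\tilde z)$ is the family \eqref{data} with some $s_1>0$. This is a pair \eqref{ode} with parameter $-\lambda'$. Put $X_2=\dot X_1$ and $X_4=\dot X_3$, and set $\lambda'=\lambda$. Then
\[
X_1\times X_2=q^2Je^{2\lambda\theta},\qquad X_3\times X_4=-q^2\tilde Je^{-2\lambda\theta}.
\]
By \eqref{comm}, the numbers $p_{ab}=\int X_a\times X_b\,d\mu$ are the cross products of four plane vectors. They satisfy Pl\"ucker's identity
\[
p_{12}\,p_{34}=p_{13}\,p_{24}-p_{14}\,p_{23}.
\]
Lemma \ref{real} and Fatou's lemma give
\begin{align*}
\liminf_{\lambda\to\infty}\frac{\log p_{12}}{2\lambda}&\ge\operatorname*{ess\,sup}(\theta+y),\\
\liminf_{\lambda\to\infty}\frac{\log|p_{34}|}{2\lambda}&\ge y_1-\operatorname*{ess\,inf}(\theta+y).
\end{align*}
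In the other four integrals the factors $e^{\pm\lambda\theta}$ cancel. By \eqref{upper}, each is at most $\lambda^Ce^{\lambda(2Y-y_1)}\int q(1+\theta^2)\,d\mu$. Thus the essential oscillation of $\theta+y$ is at most $2(Y-y_1)$. Letting $s_1\to s_*$, we find that $\theta+y$ is constant $\mu$-a.e. The reflection $\theta\mapsto-\theta$ shows the same for $\theta-y$.

If the constant value of $y$ is positive, $\mu$ is concentrated at one point. There $X_1\times X_2>0$, so \eqref{comm} gives $|\mu|=|\mu|^2$.

If $y=0$, then $q\le q_{cr}$, and we argue as in \cite{CDSW}. Add the mass $1-|\mu|$ at $q=0$. Since $\theta$ is constant, relation \eqref{comm} for $(Q_0,\overline{Q_0})$ becomes
\[
\iint\big(q\hr(q)-q'\hr(q')\big)(q-q')\,d\mu\,d\mu=0 .
\]
As $q\hr(q)$ is strictly increasing on $[0,q_{cr}]$, $q$ is constant and the added mass is zero.
\end{proof}

\section{Convergence to a Conical Entropy Solution}

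\begin{theorem}\label{main}
Let $1<\gamma<2$ and $0<\beta<\beta'<\pi/2$. There is $M_0=M_0(\gamma,\beta,\beta')$ such that the following hold for every $M_\infty\ge M_0$ and every compact $\mathcal O\subset\{\vartheta\le\beta\}$ with connected complement.
\begin{enumerate}
\item[(i)] There is a conical entropy solution $f$, in the sense of Definition \ref{def}, with $f=f_\infty$ on $\{\vartheta\ge\beta'\}$.
\item[(ii)] On $\Omega_0=\Omega\cap\{f<1\}$ we have $f=\sin\phi$, where $\phi$ is the limit in $W^{1,p}_{loc}(\Omega_0)$, $p<\infty$, of a sequence of solutions of \eqref{visc}--\eqref{bc}.
\item[(iii)] For every center and almost every radius such that $\overline B\subset\Omega_0$,
\begin{equation}\label{EI}
\int_{\partial B}G\cdot\n_B+\mathcal T_B(\phi)\ge\int_B\Sigma .
\end{equation}
Here $\n_B$ is the outer normal, and $G,\Sigma$ are evaluated with $\sigma=q$ and $T=\tan\phi$.
\end{enumerate}
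\end{theorem}

\begin{proof}
\emph{Step 1: Strong convergence.}
Choose $M_0$ so that $q_\infty\ge1/2$, $q_0>q_{cr}$, and $j\le\min\{j_0,1/4\}$. Take the solutions of Proposition \ref{H-1}. By Proposition \ref{basic}(iii), a subsequence converges locally uniformly on $\Omega\cup\Gamma$ to a locally Lipschitz function $\phi\ge\phi_0$, with $\phi=\phi_0$ on $\Gamma$. Define $f=\sin\min\{\phi,\pi/2\}$ in $\Omega$, and $f=f_\infty$ on $\{\vartheta\ge\beta'\}$.

The set $\Omega_0=\{\phi<\pi/2\}$ is covered by discs to which Proposition \ref{H-1} applies. On each of them, $q^\e-\sigma^\e\to0$ in $L^2$ by \eqref{elem}. The div--curl lemma \cite{Ta} says that the cross product of two bounded sequences with divergences compact in $H^{-1}_{loc}$ passes to the weak limit. So the Young measure of $(\sigma^\e,\theta^\e)$ on $[0,1]\times\mathbb S$ satisfies \eqref{comm} at almost every point. By Theorem \ref{reduce}, along a subsequence,
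\[
\nabla\phi^\e\to\nabla\phi,\qquad\rho^\e\to\hr(q),\qquad q\le1\qquad\text{a.e. in }\Omega_0 .
\]
This proves (ii) and Definition \ref{def}(i).

\medskip
\noindent\emph{Step 2: Conservation of mass.}
Pass to the limit in \eqref{mass}, with $\psi\in W^{1,\infty}(S^2\setminus\mathcal O)$. The integrand on the left converges a.e., with limit zero off $\Omega_0$, and it is bounded in $L^2$ by Proposition \ref{basic}(iv). The last term vanishes by \eqref{small}. Theorem \ref{attach} gives $q\rho_\Gamma=j$. Therefore
\[
\int_\Omega R\,(2g^2f\psi-\nabla f\cdot\nabla\psi)
=j\cos^{2n+1}\phi_0\int_\Gamma g\psi
=\int_\Gamma\hr(q_\infty)\,\psi\,\nabla f_\infty\cdot\n .
\]
The free stream in $\{\vartheta>\beta'\}$ contributes the opposite boundary term. This proves Definition \ref{def}(ii).

\medskip
\noindent\emph{Step 3: The entropy inequality.}
The functional $P_B$ is lower semicontinuous under uniform convergence. Indeed, if $|\tilde\phi-\phi|\le\eta$, every component of $B\cap\{\phi>t\}$ which meets $\{\phi>t+2\eta\}$ contains a component of $B\cap\{\tilde\phi>t+\eta\}$, and Fatou's lemma applies. Hence $\limsup\mathcal T_B(\phi^\e)\le\mathcal T_B(\phi)$ for almost every radius.

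Integrate \eqref{ent} over $B$, use Lemma \ref{GB}, and average in the radius against a nonnegative bounded weight. The term $\delta\nabla h$ disappears by \eqref{small}. Since $\mathcal T_B(\phi^\e)$ is bounded above and $\D+\Sigma$ is bounded below, Fatou's lemma gives \eqref{EI}.

\medskip
\noindent\emph{Step 4: Admissibility of jumps.}
No jump occurs where $f=1$, because $|\nabla f|^2\le g^2(1-f^2)$. At a jump point $x_0$, rotate and dilate so that $g(x_0)=1$ and $\phi=\arcsin f$ blows up to
\[
\phi_*=\tau x_2+a^\pm x_1\qquad\text{for }\pm x_1>0 .
\]
Write $q(a)=\sqrt{a^2+\tau^2}$. By Step 2, the two numbers $a^\pm\hr(q(a^\pm))$ have a common value $m_0$. We must exclude $a^-<a^+$.

If $x_0\in\Gamma$, the blow-up is linear on the outer half-plane. So the jump line is tangent to $\Gamma$, and we may take $\tau=0$ and $a^-=q_0>q_{cr}$. The only other root of $a\hr(|a|)=j$ is subsonic, whence $a^+<a^-$.

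Let $x_0\in\Omega_0$ and suppose $a^-<a^+$. After a reflection, $m_0\ge0$. Since $\Sigma$ is locally bounded below, the limit argument of Step 3, applied to the blow-up of \eqref{EI}, gives
\[
\int_{\partial B}G\cdot\n_B+\mathcal T_B(\phi_*)\ge0
\]
on the unit disc. The Gauss--Bonnet formula for the polygonal level curves of $\phi_*$ gives $\mathcal T_B(\phi_*)=2\int_{a^-}^{a^+}\tau^2q^{-2}\,da$. Also $\frac d{da}(a\log q-a)=\log q-\tau^2q^{-2}$. So the inequality reads
\begin{equation}\label{jump}
\int_{a^-}^{a^+}\log q(a)\,da-\Big[a\,h\big(\hr(q(a))\big)\Big]_{a^-}^{a^+}\ge0 .
\end{equation}
If $m_0=0$, the bracket vanishes and the integral is negative. If $m_0>0$, use $\frac d{da}(a\,h(m_0/a))=\log\sigma(m_0/a)$ to write the left side of \eqref{jump} as
\[
\int_{a^-}^{a^+}\log\frac{q(a)}{\sigma(m_0/a)}\,da .
\]
The function $a(1-\tau^2-a^2)^n$ first increases and then decreases on $[0,\sqrt{1-\tau^2}]$, so it exceeds $m_0$ on $(a^-,a^+)$. This means $q(a)<\sigma(m_0/a)$, and the integral is again negative. Both cases contradict \eqref{jump}.
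\end{proof}

\begin{remark}
Some lower bound on $M_\infty$ is necessary in Theorem \ref{main}. For the circular cone $\mathcal O=\{\vartheta\le\beta\}$, the balance of mass in $\{\vartheta<\beta',\ X_3<1\}$ requires
\[
q_\infty\hr(q_\infty)\tan^2\beta'\le q_{cr}\hr(q_{cr})(\tan^2\beta'-\tan^2\beta).
\]
This fails for $M_\infty$ near $1$, and it forces $M_0\to\infty$ as $\beta'\to\beta$.
\end{remark}

\section{Solvability of the Viscous Problem}

\begin{theorem}
Let $\e$ be small enough for \eqref{inv} to hold, let $\delta>0$, and let $0<2j\le\rho^*$. Then \eqref{visc}--\eqref{bc} has a solution with $\phi\in C^3(\overline{\Omega^\e})$, $\rho\in W^{2,p}(\Omega^\e)$ for all $p<\infty$, and $0<\rho\le\rho^*$ on $\overline{\Omega^\e}$.
\end{theorem}

\begin{proof}
Let $\mathcal X=\{\bar\rho\in L^2(\Omega^\e):0\le\bar\rho\le\rho^*\}$. For $\bar\rho\in\mathcal X$, solve
\[
\e^2\Delta w=g^2\sigma^2(\bar\rho)w,\qquad w=1\ \text{on }\Gamma,\qquad\nabla w\cdot\n=0\ \text{on the wall}.
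\]
The two parts of the boundary are disjoint smooth closed curves, so $w$ is bounded in $W^{2,p}$ uniformly on $\mathcal X$. Comparison with the solution for $\sigma=1$ gives $0<c\le w\le1$. Hopf's lemma gives $\nabla w\cdot\n<0$ on $\Gamma$. Put $\phi=\phi_0-\e\log w\ge\phi_0$. This function solves the first equation of \eqref{visc} with $\bar\rho$, and it depends continuously on $\bar\rho$ in $C^1(\overline{\Omega^\e})$.

Since $\rho\sigma^2(\rho)=\rho-\rho^\gamma$, the function $F(x,\cdot)$ has a Lipschitz constant $L>0$ independent of $\bar\rho$. By \eqref{inv},
\[
0\le F(x,\bar\rho)+L\bar\rho\le L\rho^* .
\]
Solve the linear problem
\[
\nabla\phi\cdot\nabla\rho-\delta\Delta\rho+L\rho=F(x,\bar\rho)+L\bar\rho,
\]
with $\delta\nabla\rho\cdot\n=gq(\rho-\rho_\Gamma)$ on $\Gamma$ and $\nabla\rho\cdot\n=0$ on the wall. After multiplication by $e^{-\phi/\delta}$ it is symmetric and coercive. So it has a unique solution, which is bounded in $H^1$ and depends continuously on $\bar\rho$. As $0<\rho_\Gamma\le\rho^*$, the maximum principle gives $\rho\in\mathcal X$.

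Schauder's theorem now gives a fixed point of $\bar\rho\mapsto\rho$, which solves \eqref{visc}--\eqref{bc}. On $\Gamma$ the functions $q$ and $\rho_\Gamma$ belong to $W^{1-1/p,p}$, so $\rho\in W^{2,p}(\Omega^\e)$. The strong maximum principle, Hopf's lemma, and $q\rho_\Gamma>0$ give $\rho>0$ on $\overline{\Omega^\e}$. Then $\sigma^2\in C^{1,\alpha}$ for every $\alpha<1$, and the Schauder estimates give $\phi\in C^{3,\alpha}(\overline{\Omega^\e})$.
\end{proof}

\end{document}
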